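# Percolation, robust reconstruction on arbitrary trees and optimal recovery of inhomogeneous block models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sparse two-community block models in which each pair of vertices has its own known within-class and between-class edge probabilities. Under sparsity and expansion assumptions, we determine the largest fraction of labels that can be recovered, and we attain it in polynomial time at every signal-to-noise ratio. The main tool is a comparison between the Ising broadcast process and Bernoulli percolation that holds on every tree. It also proves the conjecture of Mossel, Neeman and Sly that noise at the leaves of a general tree does not change the reconstruction accuracy, and it identifies exactly which noise levels are harmless.

## 1. Introduction

### 1.1. Sparse block models

In the classical sparse block model, $n$ vertices receive random signs. Two vertices are joined with probability $a/n$ if their signs agree and $b/n$ if they differ. Decelle et al. [8] predicted that the signs can be estimated better than by chance exactly when $(a-b)^2>2(a+b)$. This was proved in [15, 16, 18].

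Mossel, Neeman and Sly [17] asked how accurate an estimator can be. For $(a-b)^2\ge C(a+b)$, they showed that the answer is the reconstruction accuracy on a Poisson tree, and that an efficient algorithm attains it. Their key step was that noise at the leaves does not lower the accuracy on this tree. They conjectured that the same holds at every signal-to-noise ratio and on general trees.

Abbe et al. [2] reduced the constant $C$. Yu and Polyanskiy [24] removed the restriction altogether, by proving that belief propagation has at most one nontrivial fixed point on Galton–Watson trees and on some other recursively generated trees. Hopkins et al. [12] recently obtained the optimal accuracy in nearly linear time and under adversarial corruptions. For more communities, see [7, 10].

These results rely on homogeneity, which reduces the tree problem to a fixed point equation. For inhomogeneous graphs whose mean matrix has low rank, Stephan and Massoulié [23] obtained spectral estimators correlated with the truth, but not optimal accuracy.

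### 1.2. Our results: Optimal reconstruction without homogeneity

We replace $a/n$ and $b/n$ by two matrices, which need not have low rank, constant row sums or a limit.

**Theorem 1.1 (informal).** *Consider a two-community block model with known matrices of edge probabilities that are sparse and expand on large sets. The optimal accuracy is the reconstruction accuracy on the associated multi-type tree, and a polynomial-time algorithm attains it with probability tending to one.*

Constant matrices give the theorems of [17, 24] on optimal recovery. In general there is no single fixed point equation to study, so we prove an inequality for individual trees. Keep each edge with probability equal to its squared correlation. We show that extra observations help to estimate the root if and only if they help to connect the root to the observed set, with bounds independent of the tree. This settles the conjecture of [17] for general trees.

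### 1.3. Where the ideas come from

- *Percolation.* It is known to control the total information about the root [9, 14, 19], and to bound information on general graphs [1, 20]. We need a version for the increment of information over an arbitrary set of earlier observations.
- *Channel comparison.* Lemma 3.3 is a quantitative, infinitesimal form of the stringy tree lemma of [9], whose strict form drives [24]. The use of $\mathbb E\sqrt{1-X^2}$ follows [2], and the replacement of subtrees by extremal channels follows [11].
- *Path statistics.* We use self-avoiding paths [15, 13], color coding [4], and second moments over random paths [3]. Lemma 5.2 resembles Sinai's local limit theorem for polymers [21]. The idea of describing a global statistic locally and then rounding it at random appears, for the classical model, in [12].

## 2. Definitions and main results

### 2.1. The block model

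**Definition 2.1.** Let $(a_{uv})$ and $(b_{uv})$ be symmetric $n\times n$ matrices of probabilities with zero diagonal. Give the vertices independent uniform labels $\sigma_v\in\{\pm1\}$. Form $G$ by joining $u$ and $v$ independently, with probability $a_{uv}$ if $\sigma_u=\sigma_v$ and $b_{uv}$ otherwise. Put
$$w_{uv}=\frac{a_{uv}+b_{uv}}2,\qquad \theta_{uv}=\frac{a_{uv}-b_{uv}}{a_{uv}+b_{uv}},\qquad K_{uv}=w_{uv}\theta_{uv}^2,$$
with $0/0=0$. Write $K(A,A')=\sum_{u\in A,v\in A'}K_{uv}$ and $w_*=\max\{1/n,\max_{u,v}w_{uv}\}$.

**Assumption 2.2.**

1. There are constants $d\ge1$ and $\theta_*\in[\frac12,1)$ such that $\sum_vw_{uv}\le d$ and $|\theta_{uv}|\le\theta_*$. Moreover $w_*\log^2n\to0$.
2. For each $\eta>0$ there is $c(\eta)\in(0,1]$ such that, for large $n$, we have $K(A,A^c)\ge c(\eta)n$ whenever $\eta n\le|A|\le(1-\eta)n$.

This covers the probabilities $a(u/n,v/n)/n$ and $b(u/n,v/n)/n$, for continuous positive symmetric functions that differ at every point of the diagonal. It also covers the probabilities $a/D\neq b/D$ on the edges of any $D$-regular expander with $D\gg\log^2n$.

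Some condition like part 2 is needed: if the model has two disconnected halves, their relative sign cannot be learned. We expect that $w_*\to0$ would suffice in part 1, but we do not prove this.

### 2.2. Broadcasting and percolation on trees

Let $T$ be a locally finite tree with root $\rho$ and levels $L_k$. The edge above $v$ carries a parameter $\theta_v$ with $|\theta_v|\le\theta_*$. In the *broadcast process*, $\sigma_\rho$ is uniform, and each other vertex $v$ copies its parent's label with probability $(1+\theta_v)/2$, independently. In the associated *percolation*, the edge above $v$ is open with probability $\theta_v^2$, and $\mathcal C$ denotes the open cluster of $\rho$.

### 2.3. Reconstruction probabilities on trees and graphs

Let $T(v)$ be the Galton–Watson tree with types in $[n]$ whose root has type $v$, and in which a vertex of type $u$ has $\mathrm{Pois}(w_{ux})$ children of each type $x$. An edge between types $u$ and $x$ has parameter $\theta_{ux}$. With the tree and its types observed, let $X^{(k)}=\mathbb E[\sigma_\rho\mid\sigma_{L_k}]$. Define
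$$p_T=\frac12+\frac1{2n}\sum_v\lim_{k\to\infty}\mathbb E_{T(v)}|X^{(k)}|,\qquad \operatorname{acc}(\hat\sigma)=\frac12+\frac1{2n}\Big|\sum_v\hat\sigma_v\sigma_v\Big|.$$
The limit exists because $X^{(k)}$ is a reverse martingale. Note that $p_T$ depends on $n$.

### 2.4. Our results

**Theorem 2.3.** *Suppose that Assumption 2.2 holds.*

1. *Every estimator $\hat\sigma(G)$ satisfies $\Pr(\operatorname{acc}(\hat\sigma)\ge p_T+\varepsilon)\to0$ for every $\varepsilon>0$.*
2. *If $\liminf p_T>\frac12$, there is a randomized polynomial-time algorithm, given $G$ and the two matrices, with $\Pr(\operatorname{acc}(\hat\sigma)\ge p_T-\varepsilon)\to1$ for every $\varepsilon>0$.*
3. *If $\bar h=\frac1n\sum_v\Pr_{T(v)}(|\mathcal C|=\infty)$, then $\bar h/4\le p_T-\frac12\le\sqrt{\bar h}/2$.*

When $p_T\to\frac12$, every output is optimal, since $\operatorname{acc}\ge\frac12$. Part 3 therefore locates the recovery threshold. The main technical result is the following.

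**Theorem 2.4.** *There are $C,\gamma>0$, depending only on $\theta_*$, with the following property. For any finite tree and any vertex sets $B\subseteq B'$, put*
$$\mathcal E=\mathbb E\big(\mathbb E[\sigma_\rho\mid\sigma_{B'}]-\mathbb E[\sigma_\rho\mid\sigma_B]\big)^2,\qquad \mathcal Q=\Pr(\mathcal C\text{ meets }B'\text{ but not }B).$$
*Then $\mathcal E\le C\mathcal Q^\gamma$ and $\mathcal Q\le C\mathcal E^\gamma$.*

**Theorem 2.5.** *Let $T$ be any infinite, locally finite tree. Let $\tau_v$ be $\sigma_v$ flipped independently with probability $\delta_v\in[0,\frac12]$, and put $Y^{(k)}=\mathbb E[\sigma_\rho\mid\tau_{L_k}]$. Mark each vertex independently with probability $(1-2\delta_v)^2$. Then $\mathbb E(X^{(k)}-Y^{(k)})^2\to0$ if and only if*
$$\Pr(\mathcal C\text{ is infinite and has no marked vertex in }L_k)\to0 .$$
*This holds whenever $\sup_v\delta_v<\frac12$. In that case the noisy and noiseless accuracies have the same limit.*

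The last assertion is the conjecture of [17]. It fails without the assumption $\theta_*<1$, for example on a noiseless path.

### 2.5. Algorithm outline

From the matrices alone, we find a large set $S$ carrying a rapidly mixing Markov chain. We use this chain to weight long self-avoiding paths between two vertices $u,v\in S$. The weighted sum is close to a product $W_uW_v$, where $W_u$ is a linear statistic of the hidden labels near $u$. This reveals $W$ up to one global sign. Rounding $W$ gives independent noisy labels on a set of vertices surrounding a target vertex, and we run belief propagation from them. Theorem 2.4 shows that neither the noise nor the restriction to $S$ costs anything.

The letters $c,C$ denote positive constants that may change from line to line. They depend only on $\theta_*$ in Section 3, and also on the constants of Theorem 2.3 afterwards. As in [17], arithmetic on real numbers has unit cost.

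## 3. Robust reconstruction on arbitrary trees

### 3.1. Magnetization

Let $T$ be finite. After changing the signs of some labels, we may assume $\theta_v\ge0$. Write $u\le v$ if $u$ lies on the path from $\rho$ to $v$, and put $\Theta_v=\prod_{\rho<u\le v}\theta_u^2$.

We allow each leaf to be observed through its own symmetric channel, possibly perfect or useless. Observing $\sigma_B$ is a special case, once the proper descendants of $B$ are deleted. Let $X_u$ be the conditional mean of $\sigma_u$ given the observations in the subtree $T_u$, and put $x_u=\mathbb EX_u^2$. The law of $X_u$ is symmetric, and conditioning on $\sigma_u$ multiplies it by the density $1+\sigma_uX_u$.

For a symmetric random variable $y\in(-1,1)$, define
$$f^y(x)=\mathbb E[(1+xy)f(z)],\qquad z=\frac{x+y}{1+xy}.$$
For two such variables, define the law of $y'\star y$ by $\mathbb Ef(y'\star y)=\mathbb Ef^y(y')$. This operation is commutative and associative. By Bayes' rule, $X_u$ is distributed as the $\star$-product of the variables $\theta_iX_i$ over the children $i$ of $u$. Direct computation gives
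$$(f^y)''(x)=\mathbb E\Big[\frac{(1-y^2)^2}{(1+xy)^3}f''(z)\Big],\qquad 1-z^2=\frac{(1-x^2)(1-y^2)}{(1+xy)^2}.\tag{3.1}$$
The second identity shows that $\mathbb E\sqrt{1-y^2}$ is multiplicative under $\star$, and that $\mathbb E(1-y^2)$ is supermultiplicative. Thus $z=y_1\star\dots\star y_s$ satisfies
$$\prod_i(1-\mathbb Ey_i^2)\le1-\mathbb Ez^2\le\mathbb E\sqrt{1-z^2}\le\exp\Big(-\frac12\sum_i\mathbb Ey_i^2\Big).\tag{3.2}$$

Suppose now that $\sigma_B$ is observed. Let $q_u$ be the probability that $u$ is connected to $B$ inside $T_u$, and put
$$\lambda_u=-\log(1-q_u),\qquad \hat\lambda_u=-\log(1-\theta_u^2q_u).$$
For $u\notin B$ we have $\lambda_u=\sum_i\hat\lambda_i$, summed over the children of $u$. Also
$$\hat\lambda_u\le\theta_*^2\lambda_u,\qquad \hat\lambda_u\le\theta_u^2q_u/(1-\theta_*^2).\tag{3.3}$$

**Lemma 3.1.** *We have $q_u/2\le x_u\le q_u$. Moreover $e^{-\lambda_u}\le1-x_u\le e^{-c_0\lambda_u}$, where $c_0=(1-\theta_*^2)/4$.*

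*Proof.* Induction and (3.2) give $x_u\le q_u$. For the lower bound, take $u=\rho$ and discard the vertices with $\Theta_v=0$. Lyons' theorem [14] (see also [6]) states that $q_\rho\le2/\min_\mu I(\mu)$. Here $\mu$ ranges over probability measures on $B$, and $I(\mu)=\sum_{v,v'}\mu(v)\mu(v')/\Theta_{v\wedge v'}$.

The statistic $\ell=\sum_v\mu(v)\sigma_v/\sqrt{\Theta_v}$ has $\mathbb E\ell\sigma_\rho=1$ and $\mathbb E\ell^2=I(\mu)$. So $x_\rho\ge1/I(\mu)$ by Cauchy–Schwarz. The last inequality of the lemma now follows from (3.2) and (3.3). ∎

The bounds $q_u/2\le x_u\le q_u$ hold for arbitrary edge parameters in $[0,1]$.

### 3.2. The influence of a subtree

Return to general symmetric observations at the leaves. Put $\psi_\rho(x)=x^2$. For a child $i$ of $u$, put $\psi_i(x)=\psi_u^{y_{-i}}(\theta_ix)$, where $y_{-i}$ is the $\star$-product of $\theta_jX_j$ over the other children $j$. Then $\psi_u$ does not depend on the observations in $T_u$, and
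$$x_\rho=\mathbb E\psi_u(X_u).$$

**Lemma 3.2.** *There is a positive measure $\nu_u$ on $[0,\theta_*^2]$, of mass at most $\Theta_u$, such that*
$$\psi_u(x)=\psi_u(0)+\int\frac{x^2}{1-tx^2}\,d\nu_u(t).$$

*Proof.* Assume $u\ne\rho$, and replace $T_u$ by a single observation with magnetization $X_u=\pm x$. Then $x_\rho=\psi_u(x)$.

Given the observations outside $T_u$, let $\alpha$ and $\beta$ be the means of $\sigma_\rho$ and $\sigma_u$, and let $\kappa$ be their covariance. Then $|\beta|\le\theta_*$. The outcome $X_u=\pm x$ has conditional probability $(1\pm\beta x)/2$, and it changes the mean of $\sigma_\rho$ to $\alpha\pm\kappa x/(1\pm\beta x)$. Hence
$$\psi_u(x)=\mathbb E\Big[\alpha^2+\frac{\kappa^2x^2}{1-\beta^2x^2}\Big].$$
Induction with (3.1) gives $\psi_u''(x)\le2\Theta_u(1-x^2)^{-3/2}$. At $x=0$ this bounds the mass. ∎

Define $\Delta_u=\mathbb E[X_u\psi_u'(X_u)]\ge0$. This is the sensitivity of $x_\rho$ to a rescaling of $X_u$. The next lemma says that a vertex is more sensitive than all its children together, by a margin determined by their information. Its proof is in Appendix A.

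**Lemma 3.3.** *For every vertex $u$ that is not a leaf,*
$$\Delta_u\ge\sum_i\Delta_i\exp\Big(c\sum_{j\ne i}\theta_j^2x_j\Big),$$
*where $i$ and $j$ range over the children of $u$.*

### 3.3. Combining the estimates

*Proof of Theorem 2.4.* Use primes for quantities defined by $B'$. Then $\mathcal E=x'_\rho-x_\rho$ and $\mathcal Q=q'_\rho-q_\rho$.

Put $\Lambda=2/c_0$, and call $u$ *unbalanced* if $\lambda'_u>\Lambda\lambda_u$. Every vertex of $B'\setminus B$ is unbalanced. On each path from the root, stop at the first vertex that is unbalanced, lies in $B$, or is a leaf. Let $\Pi$ be the set of stopping vertices, and $\Pi^*$ the set of unbalanced ones. At vertices of $\Pi\setminus\Pi^*$, the two systems give the same magnetization and connection probability. Define
$$H_v=\sum_{u\le v}\lambda_u,\qquad F=\sum_{v\in\Pi^*}\Theta_vq'_ve^{-2\Lambda H_v}.$$
We show that both $\mathcal E$ and $\mathcal Q$ lie between $cF$ and $CF^\gamma$, which proves the theorem.

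*Lower bounds.* Let $u$ lie strictly above $\Pi$. We switch its children from the unprimed to the primed system one at a time. At each step, the $\star$-product $y$ over the other children has $1-\mathbb Ey^2\ge e^{-\lambda'_u}$. For $f(x)=x^2$, equation (3.1), the symmetry of $y$ and Jensen's inequality give
$$(f^y)''\ge2\,\mathbb E(1-y^2)^2\ge2e^{-2\lambda'_u}.$$
Since $X_i$ is a conditional expectation of $X_i'$, it follows that
$$x'_u-x_u\ge e^{-2\lambda'_u}\sum_i\theta_i^2(x'_i-x_i).$$
The same inequality holds for $q$, by telescoping $1-q_u=\prod_i(1-\theta_i^2q_i)$.

For $v\in\Pi^*$, Lemma 3.1 shows that both $x_v'-x_v$ and $q_v'-q_v$ are at least
$$e^{-\lambda_v}-e^{-c_0\lambda_v'}\ge e^{-\lambda_v}(1-e^{-c_0\lambda'_v/2})\ge\tfrac{c_0}2e^{-\lambda_v}q'_v .$$
Since $\lambda'_u\le\Lambda\lambda_u$ above $\Pi$, iteration gives $\mathcal E,\mathcal Q\ge c_0F/2$.

*Two interpolations.* Delete everything below $\Pi$. Assign to each $v\in\Pi$ a number $\alpha_v(t)=\alpha_v(0)+t\beta_v$, for $0\le t\le1$. Outside $\Pi^*$, take $\alpha_v(t)=q_v\in\{0,1\}$. On $\Pi^*$ we make two different choices.

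(a) Take $\alpha_v(0)=x_v$ and $\alpha_v(1)=\min\{1,q'_v/(1-\theta_*^2)\}$. Let $f(t)$ be the value of $x_\rho$ when each $v\in\Pi$ has magnetization $\pm\sqrt{\alpha_v(t)}$.

A function $\psi$ as in Lemma 3.2 is convex and increasing in $x^2$. Hence $\mathbb E\psi(X_v)\ge\psi(\sqrt{\alpha_v(0)})$. Also $\mathbb E\psi(X'_v)\le\psi(\sqrt{\alpha_v(1)})$, because $\mathbb E[X_v'^2/(1-sX_v'^2)]\le q_v'/(1-\theta_*^2)$ for $s\le\theta_*^2$. Replacing the subtrees one at a time gives $\mathcal E\le f(1)-f(0)$.

(b) Take $\alpha_v(0)=q_v$ and $\alpha_v(1)=q_v'$. Mark each $v\in\Pi$ with probability $\alpha_v(t)$, and let $f(t)$ be the probability that $\mathcal C$ contains a marked vertex. Then $\mathcal Q=f(1)-f(0)$.

In either case let $D_v=\partial f/\partial\alpha_v\geq 0$. Let $\Sigma_v=\sum_j\hat\lambda_j$, where $j$ ranges over the siblings of the vertices on the path to $v$. We claim that, for $v\in\Pi^*$,
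$$\beta_vD_v\le C\Theta_vq'_v,\qquad \beta_v\le\frac Ct\alpha_v(t)e^{-c_0\lambda_v},\qquad \sum_{v\in\Pi^*}\alpha_v(t)D_ve^{c\Sigma_v}\le1.\tag{3.4}$$

The first bound holds because $\beta_v\le Cq_v'$ and $D_v\le C\Theta_v$; in case (a) the latter is Lemma 3.2. The second follows from $\alpha_v(t)\ge t\beta_v$ when $c_0\lambda_v\le1$. Otherwise it follows from $\alpha_v(0)\ge1-e^{-c_0\lambda_v}$, which also gives $\beta_v\le e^{-c_0\lambda_v}$.

Consider the third bound in case (a). Represent the observation at each $v\in\Pi$ by a pendant edge of parameter $\sqrt{\alpha_v(t)}$. We have $\alpha_v(t)\ge q_v/2$, and halving all marking probabilities at most halves a connection probability. So Lemma 3.1 gives $x_j(t)\ge q_j/4$ in the interpolated system, and hence $\theta_j^2x_j(t)\ge c\hat\lambda_j$. Now iterate Lemma 3.3, using $\Delta_\rho\le2$ and $\Delta_v=2\alpha_vD_v$.

In case (b) we have $D_v=\Theta_ve^{-\Sigma_v(t)}$ and $\Sigma_v(t)\ge\Sigma_v$. Superadditivity gives $\sinh(\lambda_u/2)\ge\sum_i\sinh(\hat\lambda_i/2)$, which can be rewritten as
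$$q_u\ge\sum_i\theta_i^2q_i\,e^{-(\lambda_u-\hat\lambda_i)/2}.$$
Iterating this in the interpolated system gives $\sum_v\alpha_vD_ve^{\Sigma_v(t)/2}\le1$. This proves (3.4).

*Upper bounds.* By (3.3),
$$H_v=\lambda_v+\Sigma_v+\sum_{\rho<u\le v}\hat\lambda_u\le\lambda_v+\Sigma_v+\theta_*^2H_v .$$
So (3.4) gives, for some $c_1>0$,
$$\sum_{v\in\Pi^*}\beta_vD_ve^{c_1H_v}\le C/t,\qquad \sum_{v\in\Pi^*}\beta_vD_ve^{-2\Lambda H_v}\le CF.$$
With $\gamma=c_1/(c_1+2\Lambda)$, Hölder's inequality yields
$$f'(t)=\sum_{v\in\Pi^*}\beta_vD_v\le Ct^{\gamma-1}F^\gamma .$$
Integrating over $t$ completes the proof. ∎

### 3.4. Noise at the leaves

Let $\Pi$ be a finite set of vertices of depth at least $j\geq1$, none an ancestor of another. Mark $v\in\Pi$ with probability $\kappa_v$. Let $\Gamma(\kappa)$ be the probability that $\mathcal C$ meets $L_{j-1}$ but contains no marked vertex.

**Lemma 3.4.** *For $0<t\le1$, we have $\Gamma(t\kappa)\le\Gamma(\kappa)^{t(1-\theta_*^2)}$.*

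*Proof.* Condition on all edges except those entering $\Pi$. This determines whether $\mathcal C$ meets $L_{j-1}$. The conditional probability of containing no marked vertex is $\prod(1-\theta_v^2\kappa_v)$, over those $v\in\Pi$ whose parent is in $\mathcal C$. Now use $1-tx\le(1-x)^{t(1-\theta_*^2)}$ for $0\le x\le\theta_*^2$, followed by Jensen's inequality. ∎

*Proof of Theorem 2.5.* Take $\Pi=L_k$, $j=k$ and $\kappa_v=(1-2\delta_v)^2$, and write $\Gamma_k$ for $\Gamma$. Since $\Pr(\mathcal C\text{ meets }L_k)$ decreases to $\Pr(|\mathcal C|=\infty)$, we have $\Gamma_k(1)\to0$, and the stated condition is equivalent to $\Gamma_k(\kappa)\to0$. By Lemma 3.4 it holds if $\inf_v\kappa_v>0$.

Suppose that $\Gamma_k(\kappa)\to0$. Attach to each $v\in L_k$ a new leaf with edge parameter $\sqrt{\kappa_v}/2$. Let $B$ be the set of new leaves, and $B'=B\cup L_k$. Then $\sigma_B$ is distributed as a noisier version of $\tau_{L_k}$. Theorem 2.4 and Lemma 3.4 give
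$$\mathbb E(X^{(k)}-Y^{(k)})^2\le C\,\Gamma_k(\kappa/4)^\gamma\to0.$$

For the converse, put $v\in L_k$ itself in $B$ if $\kappa_v>\frac14$. Otherwise put in $B$ a new leaf attached to $v$ with parameter $\sqrt{\kappa_v}$. Now $\sigma_B$ is at least as informative as $\tau_{L_k}$, and it corresponds to marking probabilities $\kappa'\le4\kappa$. The second inequality of Theorem 2.4 gives $\Gamma_k(\kappa')\to0$. Hence $\Gamma_k(\kappa)\le\Gamma_k(\kappa'/4)\to0$. ∎

## 4. Reconstruction accuracy on multi-type Galton–Watson trees

### 4.1. The block model and its local trees

Put $r=\lceil\log\log(1/(w_*\log^2n))\rceil$, so that $r\to\infty$. We call a quantity *negligible* if it is $O(e^{-cr})$ for some $c>0$. Both $r^{Cr}(w_*\log^2n)^c$ and $r^Ce^{-cr}$ are negligible.

**Lemma 4.1.** *Let $v_1,\dots,v_s$ be distinct vertices, with $s\le r$. Outside an event of negligible probability, their labeled balls of radius $2r$ are disjoint and can be coupled to agree with independent copies of $T(v_1),\dots,T(v_s)$, including types.*

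*Proof.* Explore breadth first to depth $2r+1$, stopping if more than $N=w_*^{-1/3}$ vertices are found. By Markov's inequality, stopping has probability at most $C^r/N$.

At each step, the labels of the unseen vertices are conditionally independent, with biases $O(Nw_*)$. An edge to a previously seen vertex has probability $O(Nw_*)$. Replacing the edge indicators by Poisson variables costs $O(w_*)$. So each step can be coupled with error $O(Nw_*)$, and the total error is at most $C^rw_*^{1/3}$. ∎

### 4.2. Uniform convergence and the upper bound

On $T(v)$, the cluster $\mathcal C$ is a Poisson branching process with mean matrix $K$. Let $h_k(v)$ be the probability that it meets $L_k$. Then $h_0=1$ and $h_{k+1}=1-e^{-Kh_k}$ coordinatewise. The sequence decreases to a limit $h_\infty\le1-e^{-d}$.

**Lemma 4.2.** *We have $\frac1n\sum_v(h_k-h_\infty)(v)\le k^{-1/3}$.*

*Proof.* Let $M=\operatorname{diag}(1-h_\infty)$. Suppose that $MK$ had spectral radius greater than one, with nonnegative eigenvector $g$. For small $t>0$, the vector $h=h_\infty+tg\le1$ would satisfy $1-e^{-Kh}\ge h$. This would give $h_k\ge h$ for all $k$, which is impossible. So the self-adjoint operator $KM$ is a contraction on $\ell^2(M)$.

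The vectors $z_k=M^{-1}(h_k-h_\infty)$ decrease, and they satisfy $-\log(1-z_{k+1})=KMz_k$. Since $\log^2(1-z)\ge z^2+z^3$,
$$\sum_vM_{vv}z_{k+1}(v)^3\le\|z_k\|_M^2-\|z_{k+1}\|_M^2 .$$
Summing gives $k\sum_v(h_k-h_\infty)(v)^3\le n$. Hölder's inequality finishes the proof. ∎

Apply Theorem 2.4 with $B=L_{k'}$ and $B'=L_k\cup L_{k'}$, and let $k'\to\infty$. With Jensen's inequality, we obtain, uniformly in $n$,
$$2p_T-1\le\frac1n\sum_v\mathbb E_{T(v)}|X^{(k)}|\le2p_T-1+Ck^{-\gamma/6}.\tag{4.1}$$

*Proof of Theorem 2.3, parts 1 and 3.* Part 3 follows from Lemma 3.1 and the inequalities $\mathbb EX^2\le\mathbb E|X|\le(\mathbb EX^2)^{1/2}$.

For part 1, fix $k$ and $s$, and sample uniform vertices $v_1,\dots,v_s$. Let $I$ be the set of vertices at distance less than $k$ from the sample, and let $N$ be the total size of the balls of radius $k$. Reveal $G$ and $\sigma_{I^c}$.

The posterior of $\sigma_I$ is a product of edge factors $1+\theta_{ux}\sigma_u\sigma_x$ and non-edge factors. As $\sigma_I$ varies, the logarithm of the product of the non-edge factors changes by at most
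$$2N\max_u\Big|\sum_xw_{ux}\theta_{ux}\sigma_x\Big|+O(N^2w_*).$$
This tends to zero in probability, by Hoeffding's inequality and the tightness of $N$. So, up to $o(1)$ in total variation, the labels $\sigma_{v_i}$ are conditionally independent, with means given by the magnetizations $X^{(k)}$ of their balls.

We now apply Chebyshev's inequality three times: to the sampling, to these labels, and to the independent trees of Lemma 4.1. Outside an event of probability $O(1/(s\varepsilon^2))+o(1)$, we get
$$\Big|\frac1n\sum_v\hat\sigma_v\sigma_v\Big|\le\Big|\frac1s\sum_i\hat\sigma_{v_i}\sigma_{v_i}\Big|+\frac\varepsilon2\le\frac1n\sum_v\mathbb E_{T(v)}|X^{(k)}|+\varepsilon .$$
Choose $k$ by (4.1), and then let $s\to\infty$. ∎

### 4.3. Hitting a large set of types

From now on, put $k=\lceil\log r\rceil$ and $j=\lceil\log\log k\rceil$.

**Lemma 4.3.** *Let $S\subseteq[n]$ with $|S|\ge3n/4$. Let $\Omega$ be the event that $\mathcal C$ meets $L_{j-1}$ but has no vertex with type in $S$ and depth in $[j,k]$. Then $\frac1n\sum_v\Pr_{T(v)}(\Omega)\to0$.*

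*Proof.* Fix $\eta<1/4$. Put $S_0=S$ and $S_{i+1}=S_i\cup\{u:K(\{u\},S_i)\ge c(\eta)/2\}$. As long as $|S_i|\le(1-\eta)n$, expansion gives $|S_{i+1}\setminus S_i|\ge c(\eta)n/(2d)$. Hence $|S_l|\ge(1-\eta)n$ for some $l$ that is bounded in $n$. Put $k'=k-l$.

In any graph on $[n]$, call $v\in S_l$ *thin* if some vertex lies at distance exactly $k'$ from $v$, but at most $\sqrt k$ vertices of $S_l$ lie within distance $k'$. The ball of radius $\lfloor k'/2\rfloor$ around a thin vertex has at least $k'/2$ elements. Each vertex lies in at most $\sqrt k$ such balls. So there are at most $2n\sqrt k/k'=o(n)$ thin vertices.

Apply this to $G$ with each edge kept with probability $\theta_{uv}^2$, and use Lemmas 4.1 and 4.2. Outside an event of average probability $\eta+o(1)$, a cluster that meets $L_{j-1}$ has at least $\sqrt k$ vertices with type in $S_l$ up to depth $k'$.

Every vertex with type in $S_{i+1}\setminus S_i$ has, with conditional probability at least $1-e^{-c(\eta)/2}$, a child in $\mathcal C$ with type in $S_i$. We expose such vertices in breadth-first order and use this fact $l$ times. Outside a further event of probability $o(1)$, we find at least $c_\eta\sqrt k$ vertices with type in $S$ up to depth $k$.

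The expected number of vertices of depth less than $j$ is at most $jd^j=o(\sqrt k)$. Hence the average probability of $\Omega$ is at most $\eta+o(1)$, and $\eta$ was arbitrary. ∎

## 5. From trees to graphs

Assume that $\liminf p_T>\frac12$, so that $\bar h\ge c$ for large $n$.

### 5.1. An expanding core

**Lemma 5.1.** *In polynomial time, one can compute a set $S$ with $|S|\ge3n/4$ and a vector $\phi\in[c,1]^S$ such that*
$$k_u:=\sum_{v\in S}K_{uv}\phi_v\ge(1+c)\phi_u\qquad(u\in S),$$
*and such that the reversible chain $P_{uv}=K_{uv}\phi_v/k_u$ on $S$ has spectral gap at least $c$.*

*Proof.* For $\phi\in[0,1]^n$, let
$$J(\phi)=\tfrac12\langle\phi,K\phi\rangle-\sum_u\big(\phi_u^2/2+\phi_u^3/3\big),$$
and let $J^*$ be its maximum. Since $Kh_\infty\ge h_\infty+h_\infty^2/2$, we have $J^*\ge J(h_\infty/2)\ge\frac1{48}\sum_uh_\infty(u)^3\ge cn$.

*Near-maximizers are spread out.* We claim that for every $\eta>0$ there are $t,\beta_0>0$ with the following property: if $J(\phi)\ge J^*-2\beta_0n$, then $\phi\ge t$ outside a set of at most $\eta n$ vertices.

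Since $J(\phi)\le\frac d2\sum_u\phi_u$, there is a constant $t_0>0$ such that $\phi\ge t_0$ on at least $t_0n$ vertices. We may assume $\eta\le t_0$. Put $t_{i+1}=c(\eta)t_i/16$ and $A_i=\{\phi\ge t_i\}$. Adding $t_{i+1}$ to $\phi$ outside $A_{i+1}$ raises $J$ by at least
$$t_it_{i+1}K(A_i,A_{i+1}^c)-4t_{i+1}^2n .$$
If $\beta_0$ is small enough, this forces $K(A_i,A_{i+1}^c)\le c(\eta)n/2$ for all $i\le2d/c(\eta)$. By expansion, $|A_{i+1}\setminus A_i|\ge c(\eta)n/(2d)$ as long as $|A_i|\le(1-\eta)n$. The claim follows.

*Pruning.* Choose $\eta$, and then $\beta\le\beta_0$, so that $d\eta+2\beta/t^2<c(1/4)$. For $R\subseteq[n]$ and $S=R^c$, put
$$\omega_{uv}=K_{uv}\phi_u\phi_v,\qquad J_R(\phi)=J(\phi)-\omega(R,S).$$
The function $J_R$ is concave in the variables $\phi_u^2$, so we can maximize it to within $1/n$ in polynomial time.

Start with $R=\varnothing$ and compute such a $\phi$. Call a nonempty set $A\subseteq S$ *removable* if $|A|\le n/2$ and $\omega(A,S\setminus A)\le\beta|A|/2$. We first look for a removable singleton. If there is none, all $\omega$-degrees in $S$ lie in $[\beta/2,d]$, and we compute the spectral gap $\xi$ of $P$.

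By Cheeger's inequality [22], a level set of the second eigenvector has conductance at most $\sqrt{2\xi}$. If $\xi<\beta^2/(8d^2)$, the smaller side of this cut is therefore removable. Whenever we find a removable set, we add it to $R$ and recompute $\phi$. Otherwise we stop. There are at most $n$ rounds.

No round decreases $\max J_R+\beta|R|$. Hence, at every stage,
$$J(\phi)\ge J^*-2\beta n,\qquad \omega(R,S)\le2\beta n .$$
By the claim, $K(R,S)\le d\eta n+2\beta n/t^2<c(1/4)n$. So $|R|$ never lies in $[n/4,3n/4]$. It grows by at most $n/2$ per round, and so it stays below $n/4$.

At the end, the gap is at least $\beta^2/(8d^2)$. Also $\phi_uk_u\ge\beta/2$ on $S$, so $\phi_u\ge\beta/(2d)$. Lowering $\phi_u$ by $n^{-1/2}$ raises $J_R$ by at most $1/n$. This gives $k_u\ge\phi_u+\phi_u^2-O(n^{-1/2})\ge(1+c)\phi_u$. ∎

The stationary law $\nu(u)\propto\phi_uk_u$ is of order $1/n$, and $P_{uv}\le Cw_*$. Along any walk of length $t$ with positive probability, telescoping gives
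$$\prod P_{xy}/K_{xy}=\prod\phi_y/k_x\le Ce^{-ct}.\tag{5.1}$$
Put $g_{uv}=\theta_{uv}\phi_v/k_u$ for $u,v\in S$, and $g_{uv}=0$ otherwise. Then
$$|g_{uv}|\le C,\qquad P_{uv}=w_{uv}\theta_{uv}g_{uv},\qquad 0\le g_{uv}g_{vu}\le\theta_*^2 .$$

### 5.2. Sums over paths

For a path $\pi$, let $g(\pi)$ be the product of $g$ along it. For a vertex $x$ of $T(v)$, put
$$V_x^{(s)}=\sum_yg(x\to y)\sigma_y ,$$
where $y$ ranges over the descendants $s$ generations below $x$.

If $x$ has type in $S$, then $V_x^{(s)}$ is a martingale started at $\sigma_x$, because $\sum_yw_{xy}\theta_{xy}g_{xy}=1$. The second moment of its $s$th increment is the sum, over walks of length $s$, of $\prod wg^2=\prod P^2/K$. By (5.1) this is at most $Ce^{-cs}$. So the martingale has a limit $V_x$, and
$$\mathbb E\sigma_xV_x=1,\qquad \mathbb EV_x^2\le C,\qquad \mathbb E(V_x-V^{(s)}_x)^2\le Ce^{-cs}.\tag{5.2}$$

Let $A$ be the adjacency matrix of $G$. Let $m=\lceil C\log n\rceil$ with $C$ large, and let $(b_\ell)$ be the law of $m+\mathrm{Binom}(m,\frac12)$. For distinct $u,v\in S$, define
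$$W_u=\sum_{\pi:\,u\to\cdot,\ |\pi|=r}g(\pi)\,\sigma_{\mathrm{end}(\pi)}\prod_{e\in\pi}A_e,\qquad Z_{uv}=\frac1{\nu(v)}\sum_{\pi:\,u\to v}b_{|\pi|}\,g(\pi)\prod_{e\in\pi}(A_e-w_e).$$
Both sums run over self-avoiding paths in the complete graph on $S$. Under the coupling of Lemma 4.1, $W_u$ equals $V_\rho^{(r)}$ on $T(u)$. It depends on the hidden labels, whereas $Z_{uv}$ depends only on $G$.

**Lemma 5.2.** *Uniformly over distinct $u,v\in S$, the quantity $\mathbb E|Z_{uv}-W_uW_v|$ is negligible.*

The proof is in Appendix B.

The numbers $Z_{uv}$ can be approximated by color coding [4, 13]. For each length $\ell\le2m$, color the vertices at random with $\ell+1$ colors. Dynamic programming sums over the paths with distinct colors in time $2^\ell n^{O(1)}$, and a given path has distinct colors with probability at least $e^{-\ell-1}$.

The sum of the absolute values of all terms has expectation $n^{O(1)}$. So, with probability tending to one, averaging over polynomially many colorings gives every $Z_{uv}$ to within $1/n$. We ignore this negligible error.

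### 5.3. The algorithm

Below, each occurrence of $U$ is a fresh uniform variable on $[-1,1]$. Let $D$ be a large constant. For $u\in S$, define
$$s_u=\mathbb E_{T(u)}[\sigma_\rho\operatorname{sgn}(V_\rho-DU)].$$
Since $|\mathbb E\operatorname{sgn}(x-U)-x|\le x^2$, equation (5.2) gives $1/(2D)\le s_u\le1/2$.

**Algorithm 1.**

1. Compute $S$, $g$ and the numbers $Z_{uv}$. Estimate each $s_u$ from $n$ simulations of $T(u)$ to depth $r$.
2. Fix distinct $o_1,\dots,o_r\in S$. Among them, choose distinct $o,o',o''$ maximizing $|Z_{oo'}Z_{oo''}Z_{o'o''}|$. Put
$$\widehat W_u=Z_{uo}\,\big|Z_{o'o''}/(Z_{oo'}Z_{oo''})\big|^{1/2}$$
for $u\in S\setminus\{o\}$, and $\widehat W_u=0$ otherwise.
3. For every $v$ whose ball of radius $k$ is a tree, do the following.
   - Root the ball at $v$. On each path from $v$, find the first vertex of $S$ with depth in $[j,k]$, if there is one. Let $\Pi$ be the set of these vertices, and delete their proper descendants.
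   - For $u\in\Pi$ with parent $p$, put
   $$\tau_u=\operatorname{sgn}\Big(\frac{\widehat W_u-g_{up}\widehat W_p}{1-g_{up}g_{pu}}-DU\Big).$$
   - Run belief propagation with magnetization $s_u\tau_u$ at each $u\in\Pi$, and $0$ at the other leaves. If the result at the root is $Y$, output $\hat\sigma_v=\operatorname{sgn}(Y-U/r)$.
4. Label the remaining vertices arbitrarily.

**Lemma 5.3.** *There is a random sign $\zeta$ such that, with probability tending to one, the following holds for all but $o(n)$ vertices $v$: the error $|\widehat W_u-\zeta W_u|$ is negligible for every $u\in S$ within distance $k$ of $v$.*

*Proof.* By Lemma 4.1, the $W_{o_i}$ can be coupled with independent variables. By (5.2) and the Paley–Zygmund inequality, each has absolute value at least $\frac12$ with probability at least $c$. So with probability tending to one, at least three of them have absolute value at least $\frac12$, and all have absolute value at most $r$. By Lemma 5.2, we may also assume that all the errors $Z_{o_io_l}-W_{o_i}W_{o_l}$ are negligible.

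The chosen triple then satisfies $|W_oW_{o'}W_{o''}|\ge1/9$, so each factor is at least $1/(9r^2)$ in absolute value. Hence the normalizing factor in step 2 equals $1/|W_o|$ up to a negligible relative error. Put $\zeta=\operatorname{sgn}W_o$.

Call $u\in S$ bad if it is one of the $o_i$, if $|Z_{uo_i}-W_uW_{o_i}|>e^{-c'r}$ for some $i$, or if $|W_u|>e^{c''r}$. Here $c'$ is small and $c''$ is smaller still. The expected fraction of bad vertices is negligible, and $\widehat W_u-\zeta W_u$ is negligible at all other vertices of $S$.

The size of a ball of radius $k$ has second moment at most $C^k=r^{O(1)}$. By Cauchy–Schwarz, the expected number of vertices within distance $k$ of a bad vertex is $o(n)$. ∎

### 5.4. Calculating $v$'s label

*Proof of Theorem 2.3, part 2.* We first analyze an ideal version of step 3 on $T(v)$. It uses the exact values $s_u$ and the labels $\tau_u=\operatorname{sgn}(V_u-DU)$. Call its output $\tilde\sigma_v$.

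Given the tree cut at $\Pi$ and its labels, the subtrees below $\Pi$ are independent. By symmetry under a global sign change, the $\tau_u$ are therefore independent noisy copies of the $\sigma_u$, with correlations $s_u$. So $Y$ is the exact posterior mean of $\sigma_\rho$, and
$$\mathbb E\sigma_\rho\tilde\sigma_v\ge\mathbb E|Y|-1/r.$$

Represent the $\tau_u$ as new leaves attached with parameters $s_u$. Let $B$ be the set of these leaves, and $B'=B\cup L_{j-1}$. Since $s_u\ge1/(2D)$, Theorem 2.4, Lemma 3.4 and Jensen's inequality give
$$\mathbb E(X^{(j-1)}-Y)^2\le C\Pr\nolimits_{T(v)}(\Omega)^c ,$$
where $\Omega$ is the event of Lemma 4.3. That lemma and the first inequality of (4.1) yield
$$\frac1n\sum_v\mathbb E_{T(v)}\,\sigma_\rho\tilde\sigma_v\ge2p_T-1-o(1).\tag{5.3}$$

It remains to compare the ideal and actual outputs. Couple the ball of radius $k+r$ around $v$ with $T(v)$, and let $x$ have depth at most $k$. Split each path in $W_x$ at its first step away from the root. This writes $W_x$ as a combination of variables $V_y^{(s)}$, with $y$ of depth at most $k+1$, with $s\ge r-k-1$, and with coefficients at most $C^k$.

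By (5.2), replacing these variables by their limits causes a negligible error in mean. After this replacement, for $u\in\Pi$ with parent $p\in S$,
$$W_u=V_u+g_{up}V',\qquad W_p=V'+g_{pu}V_u ,$$
where $V'$ collects the paths from $p$ that avoid $u$. Solving these equations gives
$$V_u=\frac{W_u-g_{up}W_p}{1-g_{up}g_{pu}},$$
and the denominator is at least $1-\theta_*^2$. If $p\notin S$, then $g_{up}=0$ and the same formula holds.

Multiply all the uniform variables of the ideal algorithm by $\zeta$, which does not change their joint law with the trees. The expected size of $\Pi$ is $r^{O(1)}$. So Lemma 5.3 shows that the actual $\tau_u$ all equal $\zeta$ times the ideal ones, with probability $1-o(1)$ on average over $v$.

With probability tending to one, all the estimates of the $s_u$ have negligible error, by (5.2) and Hoeffding's inequality. Belief propagation of depth $k$ is odd, and it is $C^k$-Lipschitz in each input. Hence $\hat\sigma_v=\zeta\tilde\sigma_v$ with probability $1-o(1)$ on average over $v$.

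The same argument applies to two vertices at once, with independent trees. Therefore $\frac1n\sum_v\zeta\hat\sigma_v\sigma_v$ has variance $o(1)$. By (5.3), its mean is at least $2p_T-1-o(1)$. ∎

## Appendix A: Proof of Lemma 3.3

Write $\psi=\psi_u$, $y_i=\theta_iX_i$, $\mu_i=\mathbb Ey_i^2$ and $M=\sum_i\mu_i$. If $\nu_u=0$, there is nothing to prove. Otherwise, by Lemma 3.2, we may rescale $\psi$ so that $2\le\psi''\le C$ on $[-1,1]$.

Put $\mathcal D(f,y)=\mathbb E[yf'(y)]$. Then $\Delta_u=\mathcal D(\psi,X_u)$ and $\Delta_i=\mathcal D(\psi^{y_{-i}},y_i)$. Since $|y_i|\le\theta_*$, equations (3.1) and (3.2) give
$$\Delta_i\le C\mu_ie^{-M/2},\qquad \Delta_u\ge2(1-e^{-M/2}).\tag{A.1}$$
This proves the lemma, for any $c\le\frac14$, when $M$ exceeds a constant $M_0$. Assume from now on that $M\le M_0$.

Let $f$ be even and convex, let $y,y'$ be independent and symmetric, and put $z=(y+y')/(1+yy')$. Differentiating the definition of $f^y$ gives
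$$\mathcal D(f,y\star y')-\mathcal D(f^{y'},y)-\mathcal D(f^y,y')=2\,\mathbb E\big[yy'\big(zf'(z)-f(z)\big)\big].\tag{A.2}$$
Given $|y|$ and $|y'|$, the variable $|z|$ takes a value $z_+$ when $yy'>0$, and a value $z_-\le z_+$ when $yy'<0$. The function $zf'(z)-f(z)$ is even, with derivative $zf''(z)$. So (A.2) is nonnegative. If $f''\ge2$, then by (3.1) it is at least
$$\mathbb E\big[|yy'|(z_+^2-z_-^2)\big]\ge4\,\mathbb E[y^2(1-y^2)]\;\mathbb E[y'^2(1-y'^2)].\tag{A.3}$$

For a set $I$ of children, let $y_I$ be the $\star$-product over $I$, and let $M_I=\sum_{i\in I}\mu_i$. We claim that
$$\mathbb E[y_I^2(1-y_I^2)]\ge cM_I.\tag{A.4}$$
Under the product measure tilted by $\prod_{i\in I}(1+y_i)$, put $h_i=\operatorname{artanh}y_i$ and $h=\sum_{i\in I}h_i$. Then $|y_I|$ is distributed as $|\tanh h|$. The $h_i$ are independent and bounded, with
$$0\le\mathbb Eh_i\le C\mu_i,\qquad \mu_i\le\mathbb Eh_i^2\le C\mu_i .$$
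Since $M_I\le M_0$, it follows that $\mathbb Eh^2\ge M_I$ and $\mathbb Eh^4\le CM_I$. So $\mathbb E[h^2;|h|\le R]\ge M_I/2$ for a constant $R$, and (A.4) follows.

A uniformly random set $I$ has $\mathbb E[M_IM_{I^c}]=\frac14\sum_{i\ne j}\mu_i\mu_j$. Choose $I$ for which the product is at least this large. Apply (A.3) to $y_I$ and $y_{I^c}$, and then use the nonnegativity of (A.2) repeatedly inside each group. This gives
$$\Delta_u-\sum_i\Delta_i\ge c_2\sum_{i\ne j}\mu_i\mu_j$$
for a constant $c_2>0$. On the other hand, (A.1) gives
$$\sum_i(e^{c(M-\mu_i)}-1)\Delta_i\le Cc\sum_{i\ne j}\mu_i\mu_j .$$
Taking $c$ small proves the lemma. ∎

## Appendix B: Proof of Lemma 5.2

**Transition probabilities.** Let $\widetilde P=(I+P)/2$. For $f\ge0$, the numbers $\langle f,P^if\rangle_\nu$ are nonnegative, and they decrease along even $i$. Expanding $\widetilde P^{2s}$ therefore gives
$$\|P^sf\|_\nu^2\le2\langle f,\widetilde P^{2s}f\rangle_\nu\le2\nu(f)^2+2e^{-cs}\|f\|_\nu^2 .$$
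The densities $f_x=P(x,\cdot)/\nu$ have squared norm at most $Cnw_*$, and $P^t(x,y)=\nu(y)\langle f_x,P^{t-2}f_y\rangle_\nu$ for $t\ge2$. By Cauchy–Schwarz,
$$P^t(x,y)\le C(n^{-1}+w_*e^{-ct})\qquad(t\ge1).\tag{B.1}$$

Choose $m$ so that $e^{-cm}\le n^{-3}$, for the constants in (5.1), in (B.1) and in the gap of $\widetilde P$. Then $\widetilde P^m(x,y)/\nu(y)=1+O(1/n)$. For $m\le\ell\le2m$ and $1\le t\le\ell$, we also have
$$P^t(x,y)\le Cw_*(nw_*)^{-t/\ell},\qquad e^{-ct}\le e^{-ct/2}(nw_*)^{-t/\ell}.\tag{B.2}$$

**Removing the middle of the paths.** For $e=xy$ with $K_e>0$, put
$$\chi_e=\sigma_x\sigma_y\,\frac{A_e-w_e}{w_e\theta_e},$$
and for an edge set $F$ put $\chi_F=\prod_{e\in F}\chi_e$. Given $\sigma$, the $\chi_e$ are independent with mean one. Their second moments equal $(1-w_e)/K_e$ plus a multiple of $\sigma_x\sigma_y$. So, whenever $F\cap F'$ is a forest,
$$\mathbb E\chi_F\chi_{F'}=\kappa(F\cap F'),\qquad \kappa(F):=\prod_{e\in F}\frac{1-w_e}{K_e}.$$
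Each factor of $\kappa$ lies in $[1,1/K_e]$.

Put $\mu(\pi)=b_{|\pi|}P(\pi)/\nu(v)$. Then
$$\sigma_u\sigma_vZ_{uv}=\sum_\pi\mu(\pi)\chi_\pi,\qquad \sum_\pi\mu(\pi)\le\frac{P^m\widetilde P^m(u,v)}{\nu(v)}\le2 .$$
Let $\pi^\circ$ consist of the first $r$ and the last $r$ edges of $\pi$, and put $Z^\circ=\sum_\pi\mu(\pi)\chi_{\pi^\circ}$. Expanding the square and using the monotonicity of $\kappa$, we get
$$\mathbb E(\sigma_u\sigma_vZ_{uv}-Z^\circ)^2\le\sum_{\pi,\pi'}\mu(\pi)\mu(\pi')\,\kappa(\pi\cap\pi')\,1\{\pi\cap\pi'\ne\pi^\circ\cap\pi'^\circ\}.\tag{B.3}$$

Fix $\pi$ and the length $\ell$ of $\pi'$. By (5.1), the path $\pi'=\pi$ contributes at most $Cne^{-cm}$. Any other $\pi'$ alternates between $i+1$ runs along $\pi$ and $i\ge1$ excursions that use no edge of $\pi$. Let the runs have lengths $t_0,\dots,t_i$. The first run is an initial segment of $\pi$ and the last is a final segment; these two may have length zero.

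Bound the runs by (5.1), the excursions by powers of $P$, and then apply (B.2). The lengths of all pieces add up to $\ell$. So, for given runs and given excursion lengths, the total of $P(\pi')\kappa(\pi\cap\pi')/\nu(v)$ is at most
$$C^{i+1}n\,(nw_*)^{-1}w_*^{\,i}\prod_{l=0}^ie^{-ct_l/2}=C^{i+1}w_*^{\,i-1}\prod_{l=0}^ie^{-ct_l/2}.$$
Given $t_0,\dots,t_i$, there are at most $(Cm^2)^{i-1}$ choices for the positions and directions of the inner runs and for the excursion lengths. Hence the terms with $i\ge2$ contribute $O(m^2w_*)$ in total. A term with $i=1$ appears in (B.3) only if $\max\{t_0,t_1\}>r$, so these terms contribute $O(e^{-cr/2})$. Thus (B.3) is negligible.

**Separating the two ends.** Fix disjoint self-avoiding paths $\alpha$ from $u$ to $x$ and $\alpha'$ from $v$ to $y$, both of length $r$. By reversibility, the coefficient of $\chi_\alpha\chi_{\alpha'}$ in $Z^\circ$ is $P(\alpha)P(\alpha')$ times the weight of the admissible middle parts. Without the requirement of self-avoidance, this weight would be
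$$P^{m-2r}\widetilde P^m(x,y)/\nu(y)=1+O(1/n).$$

Consider middle parts that visit a given vertex at a given inner time, or that visit the same vertex at two given times. Their weight is at most $Cn$ times a product of two transition probabilities whose lengths add up to at least $m-2r$. By (B.1), one factor is $O(1/n)$ and the other is $O(w_*)$. (A factor of length zero vanishes, since $x\ne y$.) So the coefficient is
$$P(\alpha)P(\alpha')\big(1+O(m^2w_*)\big).$$

We now use a counting bound. Consider a connected graph with at most $2r$ edges, and sum $\prod_ew_e$ over its embeddings with one prescribed vertex. This sum is at most $d^{2r}$. It is at most $d^{2r}w_*$ if the graph has a cycle or a second prescribed vertex. The union of two paths of length $r$ has at most $r^{Cr}$ possible shapes. Moreover $|P_e\chi_e|\le C(A_e+w_e)$, and the first two conditional moments of $A_e+w_e$ given $\sigma$ are at most $Cw_e$.

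Let $\overline W_u$ be $W_u$ with $A_e$ replaced by $A_e-w_e$. Then $\sigma_u\overline W_u=\sum_\alpha P(\alpha)\chi_\alpha$. In the product $\overline W_u\overline W_v$, an intersecting pair $\alpha,\alpha'$ forms a connected graph with two prescribed vertices. The counting bound therefore gives
$$\mathbb E\big|Z^\circ-\sigma_u\sigma_v\overline W_u\overline W_v\big|\le r^{Cr}m^2w_*,\qquad \mathbb EW_u^2+\mathbb E\overline W_u^2\le r^{Cr}.\tag{B.4}$$

**Removing the centering.** Telescope $W_u-\overline W_u$ into $r$ sums. In the $i$th sum, the $i$th edge $e$ of each path carries the factor $w_e$, and the other edges carry $A$ or $A-w$. Expand the second moment of this sum over pairs of paths $\pi,\pi'$, and let $e$ be the $i$th edge of $\pi$.

Suppose that $\pi\cup\pi'$ is a tree and $e\notin\pi'$. Flipping all labels beyond $e$ changes the sign of the term and preserves the law of the other edges. So the term has mean zero.

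In every other case, either $\pi\cup\pi'$ has a cycle, or $e$ is shared and contributes $O(w_e^2)$. The counting bound gives
$$\mathbb E(W_u-\overline W_u)^2\le r^{Cr}w_* .$$
Together with (B.3), (B.4) and Cauchy–Schwarz, this proves the lemma. ∎
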